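# The KdV equation without decay: global well-posedness above $H^{-1}$ and ill-posedness at $H^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Korteweg–de Vries equation globally in time, with continuous dependence, for every real initial datum in the uniformly local Sobolev space $H^s_{\rm ul}(\mathbb R)$, $s>-1$. This includes every bounded measurable function. No decay, periodicity, ergodicity or smallness is assumed. The result holds in a Banach space that also contains $H^{-1}(\mathbb R)$ and $H^{-1}(\mathbb T)$. The range of $s$ is optimal: perturbations that are arbitrarily small in $H^{-1}_{\rm ul}$ can instantly translate a Schwartz solution by any prescribed distance.

## 1. Introduction

We study real solutions of
$$q_t=-q'''+6qq',\qquad q(0)=q_0. \tag{1.1}$$

### Previous results

For periodic and for decaying data the Sobolev theory is complete. The equation is globally well-posed in $H^{-1}(\mathbb T)$ (Kappeler–Topalov [KT]) and in $H^{-1}(\mathbb R)$ (Killip–Vişan [KV]). Molinet [M1, M2] showed that it is ill-posed below $H^{-1}$.

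Zakharov asked what happens when the datum is merely bounded; see [R]. The best general results require high smoothness. Kotani [K] treated sufficiently smooth ergodic data. Zhang treated $C_b^n(\mathbb R)$ for large $n$; see [KKZ], where certain smooth unbounded data are also admitted.

Rough non-decaying data have been treated only under structural assumptions:

- decay at $+\infty$, for positive times [R];
- $H^{-1}(\mathbb R)$ perturbations of regular backgrounds [L];
- quasi-periodicity, locally in time [T, QP];
- almost every sample of white noise [KMV].

Chapouto, Killip and Vişan [CKV] proved that bounded solutions are unique. They point out that no robust method for a priori bounds is known, because all the conserved quantities are infinite. They leave global existence open even for $\operatorname{sgn}\sin x+\operatorname{sgn}\sin\alpha x$.

### Results

Let $\|f\|_{\rm ul}=\sup_x\|f\|_{L^2(x,x+1)}$, and define $H^s_{\rm ul}$ in the same way from local $H^s$ norms. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood–Paley projections. Let $X$ be the space of real tempered distributions with
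$$\|q\|_X^2=\sum_N b_N^2<\infty,\qquad b_N=b_N(q)=N^{-1}\|P_Nq\|_{\rm ul}.$$
The space $X$ contains $H^s_{\rm ul}$ for every $s>-1$. It also contains $H^{-1}(\mathbb R)$ and the periodic $H^{-1}$ distributions of every period. By almost orthogonality, after localizing with a band-limited weight, $X\subset H^{-1}_{\rm ul}$.

A bounded subset of $X$ is *tame* if $\sum_{N>M}b_N^2\to0$ uniformly on it as $M\to\infty$. Compact subsets of $X$ are tame, and so are bounded subsets of $H^s_{\rm ul}$, $s>-1$. Tame sets are precompact in $H^{-1}_{\rm loc}$, and their limit points lie in $X$.

Write $H_q=-\partial^2+q$, and let $g(x;\kappa,q)$ be the diagonal of the kernel of $(H_q+\kappa^2)^{-1}$. As in [KV, KMV], we interpret (1.1) at low regularity through the conservation law
$$\partial_t\frac1g=\partial_x\frac{2q-4\kappa^2}{g}. \tag{1.2}$$
Solutions in this sense are called *green solutions*.

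**Theorem 1.** *There is a unique map $S:X\to L^1_{\rm loc}(\mathbb R_t;H^{-1}_{\rm loc})$ such that:*

*(a) if $q_0$ is Schwartz, then $Sq_0$ is the Schwartz solution of (1.1);*

*(b) if a tame sequence $q_{0,n}$ converges to $q_0$ in distributions, then $Sq_{0,n}\to Sq_0$.*

*Moreover, $q=Sq_0$ has the following properties.*

*(c) For every $T$,*
$$\sup_x\int_{-T}^T\|q(t)\|_{H^{-1}(x,x+1)}\,dt\le C(T,\|q_0\|_X),$$
*and $S$ is continuous from $X$ into this norm.*

*(d) The operators $H_{q(t)}$ have a common lower bound for almost every $t$. For all large $\kappa$, (1.2) holds in $\mathcal D'(\mathbb R^2)$. For $\varphi\in C_c^\infty$, the function $t\mapsto\int\varphi/g(\cdot;\kappa,q(t))$ has a locally absolutely continuous representative, whose value at $t=0$ is $\int\varphi/g(\cdot;\kappa,q_0)$.*

For almost every $t$, the potential $q(t)$ also has a spectral characterization that does not refer to approximation (Section 3).

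For example, every Bohr almost periodic function has a global evolution, with no smoothness or Diophantine condition. By (c), this evolution is almost periodic in $x$ in the space-time norm, although Bohr almost periodicity can fail at individual times [CKV].

**Theorem 2.** *Let $q$ be a Schwartz solution of (1.1) and let $\beta>0$. There are $v_n\in C_c^\infty(\mathbb R)$ with $\|v_n\|_{L^\infty}\to0$ such that*
$$S(q(0)+v_n')\longrightarrow q(t,x+\beta)\quad\text{in }L^1_{\rm loc}((0,\infty);H^{-1}_{\rm loc}).$$
*Hence, for $s\le-1$ and $T>0$, the solution map from Schwartz space with the $H^s_{\rm ul}$ norm into $\mathcal D'((0,T)\times\mathbb R)$ is discontinuous at every nonzero datum.*

So the solution map extends continuously to $H^s_{\rm ul}$ if and only if $s>-1$. In contrast with the line and the circle, the endpoint is lost.

Theorems 1 and 2 are the new results. The next statement shows that $S$ agrees with the solutions of [KT] and [KV], and with every smooth solution that has bounded derivatives. Uniqueness of green solutions is also the subject of the recent preprint [U], and we claim no priority for it.

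**Proposition 3.** *Let $q\in C([0,T];H^{-1}_{\rm loc})$ be bounded in $H^{-1}_{\rm ul}$ and satisfy (1.2) for all large $\kappa$. Then $q$ is determined by $q(0)$. If $q(0)\in X$, then $q=Sq(0)$.*

We do not claim that $q(t)\in X$, or that $q(t)\in H^{-1}_{\rm loc}$ at every time. Even under the Airy flow, bounded data can concentrate infinite $L^2$ norm in finite time [CKV]. White noise on the line does not belong to $X$ and is not covered.

### Method

Heuristically, waves of frequency $N$ reach the origin in unit time from a distance $N^2$. In passing, they displace the slower waves by about $b_N^2$. Thus $\|q_0\|_X^2$ bounds the total displacement.

We prove a nonlinear form of this speed limit in Proposition 4.2. The product of a Weyl solution at time $t$ with the opposite Weyl solution at time $0$ is an entire function of the energy, up to a Cauchy transform. This lets us apply the maximum principle across the spectrum. Kato smoothing then turns the displacement bound into compactness.

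The use of Weyl solutions for non-decaying data follows [K, R]. The use of $1/g$ comes from [KV], and compactness through Kato smoothing is as in [M1]. The uniqueness argument is modelled on Bennewitz's proof of the Borg–Marchenko theorem [B] and on de Branges's ordering theorem [dB].

## 2. Preliminaries

### Normalization

Equations (1.1) and (1.2) are invariant under translations and under $(t,x)\mapsto(-t,-x)$. They are also invariant under the Galilean map
$$q\mapsto q(t,x+6ct)+c,\qquad \kappa^2\mapsto\kappa^2-c.$$
On bounded subsets of $H^{-1}_{\rm ul}$ the operators $H_q$ are uniformly bounded below. Taking $c$ large, we may therefore work in
$$\mathcal V=\{q\in H^{-1}_{\rm loc}\text{ real}:\ H_q\ge1\text{ as a form on }C_c^\infty\}.$$
A *regular solution* is a Galilean image of a Schwartz solution with $q(0)\in\mathcal V$. It stays in $\mathcal V$, by isospectrality. Implicit constants may depend on $T$ and on a bound for the norm of the data.

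### Weyl theory

Let $\Pi=\{\operatorname{Re}\kappa>0\}$ and $z=-\kappa^2$. A *sector* is a set $\{|\arg\kappa|\le\alpha,\ |\kappa|\ge1\}$ with $\alpha<\pi/2$. Constants in sector estimates may depend on $\alpha$. We use the following standard facts for $q\in\mathcal V$; see [EGNT, HM].

Solutions of $H_q\psi=z\psi$ lie in $H^1_{\rm loc}$. They are determined by the Cauchy data $(\psi,\psi'-Q\psi)$, where $Q'=q$. For given Cauchy data they are entire in $z$ and depend continuously on $Q\in L^2_{\rm loc}$.

Both endpoints are limit point. For $\kappa\in\Pi\cup\{0\}$ there are Weyl solutions $\psi_\pm$, square integrable at $\pm\infty$ and unique up to a factor. They have no zeros. The Green's function is
$$G(x,y)=\psi_-(x)\psi_+(y)/W\quad(x\le y),\qquad W=\psi_+\psi_-'-\psi_+'\psi_-.$$
Also $g(x;\kappa)=\int(\lambda+\kappa^2)^{-1}d\mu_x(\lambda)$, with $\mu_x\ge0$ supported in $[1,\infty)$. Put
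$$u_\pm=\psi_\pm'/\psi_\pm,\qquad m_\pm(x;\kappa)=\mp\big(u_\pm(x;\kappa)-u_-(x;0)\big).$$
The Weyl functions $m_\pm$ are continuous in $x$. They are nonnegative and increasing for $\kappa>0$, and their imaginary parts have the sign of $\operatorname{Im}\kappa^2$. Moreover $1/g=m_++m_-$. The functions $\kappa g$ and $m_\pm/\kappa$ therefore have nonnegative real part in $\Pi$.

If $q_n\to q$ in $H^{-1}_{\rm loc}$ with $q_n\in\mathcal V$, then $q\in\mathcal V$. In this case the Weyl functions converge, and the normalized Weyl solutions converge in $H^1_{\rm loc}$.

### Harmonic functions

Write
$$\mathcal P[\nu](\kappa)=\frac1\pi\int\frac{\operatorname{Re}\kappa}{|\kappa-ik|^2}\,d\nu(k).$$
A harmonic function $h\ge0$ on $\Pi$ has the form $\gamma\operatorname{Re}\kappa+\mathcal P[\nu]$, where $\gamma=\lim_{r\to\infty}h(r)/r$. Its boundary value $h(ik)$ equals the density $\nu'(k)$ almost everywhere. Harnack's inequality reads
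$$h(\kappa)\lesssim\frac{r^2+|\kappa|^2}{r\operatorname{Re}\kappa}\,h(r)\qquad(r>0). \tag{2.1}$$

The letter $\omega$ will denote a nonnegative harmonic function on $\Pi$, changing from line to line, such that $\omega(\kappa)\lesssim\log(2+|\kappa|)$ for $\operatorname{Re}\kappa\ge1$. Then
$$\int_{-N}^N\omega(ik)\,dk\lesssim N\omega(N)\lesssim N\log N\qquad(N\ge2). \tag{2.2}$$
If $p$ is analytic with $\operatorname{Re}p\ge0$ and $|p(1)|\lesssim1$, then the Schwarz lemma gives $\log^+|p|\le\log|1+p|=\omega$. If $|p(1)|\approx1$, we may apply this to $1/p$ as well, so $\big|\log|p|\big|\le\omega$. We also recall that $1+p$ is an outer function.

**Lemma 2.1.** *Let $E$ be even and entire. Suppose $\log|E|\le C_1(1+|\kappa|)^3+h$ on $\Pi$, with $h\ge0$ harmonic. Then $\log^+|E(\kappa)|\lesssim(C_1+h(1))(1+|\kappa|)^4$ on $\mathbb C$.*

*Proof.* For $\xi>0$ and $\varrho\ge1$,
$$\int_{-\varrho}^{\varrho}h(\xi+ik)\,dk\lesssim\varrho^2h(\xi+1)\lesssim\varrho^2(\xi+1)h(1).$$
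So the area integral of $h$ over $\Pi\cap\{|\kappa|\le\varrho\}$ is $O(\varrho^4h(1))$. Now use the sub-mean inequality for $\log^+|E|$ on unit discs. ∎

### Estimates on the data

Let $w_\kappa=u_--\kappa$. Let $R_\kappa=(\partial+2\kappa)^{-1}$, which is convolution with $e^{-2\kappa x}1_{x>0}$. The Riccati equation is
$$w_\kappa'+2\kappa w_\kappa+w_\kappa^2=q. \tag{2.3}$$
For $q\in X$ define
$$\varepsilon_N=N^{-1/2}+\sum_M\min\Big(\frac NM,\frac MN\Big)b_M^2,\qquad \eta(r)=r^{-1/2}+\sum_M\min\Big(1,\frac Mr\Big)b_M^2.$$
Then $\sum_N\varepsilon_N\lesssim1$ and $\sum_N\varepsilon_N\min(1,N^2/r^2)\lesssim\eta(r)$. As $r\to\infty$, $\eta(r)\to0$ uniformly on tame sets.

**Lemma 2.2.** *(a) Let $q\in\mathcal V\cap H^{-1}_{\rm ul}$. For large $\kappa$ in a sector, and for all real $\kappa\ge1$,*
$$\|w_\kappa\|_{\rm ul}\lesssim1,\qquad \|w_\kappa-R_\kappa q\|_{\rm ul}+\|2\kappa g-1\|_{L^\infty}\lesssim|\kappa|^{-1/2},\qquad |\kappa g|\approx1.$$

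*(b) Let $q\in\mathcal V\cap X$ and $L>0$. There is an even measure $\nu_L\ge0$ such that, uniformly in $L$,*
$$\big|\log|G(0,L;\kappa)|+L\operatorname{Re}\kappa+\mathcal P[\nu_L](\kappa)\big|\le\omega(\kappa), \tag{2.4}$$
$$\mathcal P[\nu_L](r)=\int_0^Lw_r\,dx+O(1)\qquad(r\ge1), \tag{2.5}$$
$$\nu_L([-N,N])\lesssim L+N,\qquad \nu_L(\{N/2\le|k|\le N\})\lesssim L\varepsilon_N+N. \tag{2.6}$$

*Proof.* (a) We have
$$\|R_\kappa q\|_{\rm ul}\lesssim1,\qquad \|R_\kappa(f_1f_2)\|_{\rm ul}\lesssim|\kappa|^{-1/2}\|f_1\|_{\rm ul}\|f_2\|_{\rm ul}.$$
For large $\kappa$, the equation $w=R_\kappa(q-w^2)$ is therefore solvable by contraction. Since $|\int_x^{x+s}w|\lesssim\sqrt s+s$, the solution $\exp\int(\kappa+w)$ decays at $-\infty$. Hence $w=w_\kappa$. The estimate for $g$ follows from
$$g(x)=\psi_-(x)^2\int_x^\infty\psi_-^{-2}=\int_0^\infty\exp\Big(-2\kappa s-2\int_x^{x+s}w\Big)ds.$$
For a bounded range of real $\kappa\ge1$, use the spectral representation of $g$ together with
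$$0\le u_-(x;r')-u_-(x;r)\le 1/g(x;r')\lesssim r'\qquad(1\le r\le r'). \tag{2.7}$$

(b) By polarization of the spectral measures, $\kappa G(0,L)=p_1-p_2$ with $\operatorname{Re}p_j\ge0$. For $r\ge1$ we have $0\le p_j(r)\le rg(0;r)+rg(L;r)\lesssim1$. The function
$$B=\frac{\kappa G(0,L)}{(1+p_1)(1+p_2)}=\frac1{1+p_2}-\frac1{1+p_1} \tag{2.8}$$
has no zeros in $\Pi$, and $|B|\le1$. Since $G(0,L)=g(L)\psi_-(0)/\psi_-(L)$,
$$-\log B(r)=rL+\int_0^Lw_r+O(1).$$
Hence $-\log|B|=L\operatorname{Re}\kappa+\mathcal P[\nu_L]$ for an even measure $\nu_L\ge0$. This proves (2.4) and (2.5).

Subtract the equations (2.3) for $r<r'$, integrate over $[0,L]$, and use (2.5) and (2.7). This gives
$$\frac2\pi\int\frac{(r'^2-r^2)k^2}{(r^2+k^2)(r'^2+k^2)}\,d\nu_L=\int_0^L(w_r^2-w_{r'}^2)\,dx+O(r'). \tag{2.9}$$
Taking $r=1$ and $r'=2N$, and using $\mathcal P[\nu_L](1)\lesssim1+L$, we obtain the first bound in (2.6).

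For the second, take $r=N$ and $r'=2N$. By (a), replacing $w_\kappa$ by $R_\kappa q$ in (2.9) costs $O((1+L)N^{-1/2})$. With $y=R_NR_{2N}q$,
$$(R_Nq)^2-(R_{2N}q)^2=(y'+4Ny)^2-(y'+2Ny)^2=2N(y^2)'+12N^2y^2.$$
Finally,
$$\|y\|_{L^\infty}^2\lesssim N^{-1},\qquad N\|y\|_{\rm ul}\lesssim\sum_M\frac{NM}{(N+M)^2}\,b_M\lesssim\varepsilon_N^{1/2}.\qquad∎$$

By reflection there is a corresponding measure $\nu_{-L}$ for the interval $[-L,0]$. We have
$$\psi_+(L)/\psi_+(0)=G(0,L)/g(0),\qquad \psi_-(L)/\psi_-(0)=g(L)/G(0,L),$$
and $\big|\log|g|\big|\le\omega$. So for every $x\ne0$,
$$\Big|\log\Big|\frac{\psi_\pm(x)}{\psi_\pm(0)}\Big|\pm x\operatorname{Re}\kappa\Big|\le\mathcal P[\nu_x]+\omega,\qquad \mathcal P[\nu_x](r)\lesssim1+|x|\quad(r\ge1). \tag{2.10}$$

## 3. A spectral characterization of the solution

Fix $q_0\in\mathcal V$. From now on $m_\pm$ denote its Weyl functions at $x=0$, and $W=m_++m_-$. Let $\Phi_0=(\phi_1,\phi_2)^T$ be the solutions for $q_0$ whose data $(\phi,\phi'-u_-(\cdot;0)\phi)$ at $0$ are $(1,0)$ and $(0,1)$. Then $\phi_1\mp m_\pm\phi_2$ are the Weyl solutions of $q_0$ that equal $1$ at the origin.

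**Definition.** A *linked system* for $q\in\mathcal V$ is a pair $\Phi=(\phi_1,\phi_2)^T$ of solutions of $H_q\phi=z\phi$ with these properties:

- its Wronskian is $1$;
- it is a real entire function of $z$ with values in $L^2_{\rm loc}$;
- $\psi_\pm:=\phi_1\mp m_\pm\phi_2$ are Weyl solutions of $q$ for $\kappa\in\Pi$.

We call $q$ a *$t$-evolute of $q_0$* if it has a linked system, of finite order on each bounded interval, such that for every $x$,
$$\log\|\psi_\pm\|_{L^2(x,\pm\infty)}\le\mp\operatorname{Re}(\kappa x-4\kappa^3t)+o(|\kappa|) \tag{3.1}$$
as $\kappa\to\infty$ along each ray from the origin in $\Pi$. Here $(x,-\infty)$ means $(-\infty,x)$.

Pairings $\langle\cdot,\cdot\rangle$ are bilinear. Let $\mu_f$ denote the spectral measure of $f$.

**Lemma 3.1.** *Let $\Phi,\tilde\Phi$ be linked systems for $q,\tilde q$. Let each of $f,\tilde f$ be a real compactly supported $L^2$ function or a Dirac mass. Then, for either choice of signs,*
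$$K(\kappa):=\frac{\langle f,\psi_\pm\rangle\langle\tilde f,\tilde\psi_\mp\rangle}{W}=E(\kappa)+\int\frac{d\sigma(\lambda)}{\lambda+\kappa^2}. \tag{3.2}$$
*Here $E$ is a real entire function of $\kappa^2$, and $\sigma$ is a real measure with $2|\sigma|\le\mu_f+\tilde\mu_{\tilde f}$.*

*Proof.* Let $\Omega$ be the matrix measure of the Herglotz function
$$\mathbf M(z)=\frac1W\begin{pmatrix}1&\frac12(m_--m_+)\\ \frac12(m_--m_+)&-m_+m_-\end{pmatrix},$$
which is the Weyl matrix of $q_0$. Put $\mathcal Ff=\langle f,\Phi\rangle$. Expanding the product gives
$$\frac{\psi_-(x)\tilde\psi_+(y)}W=\Phi(x)^T\mathbf M\tilde\Phi(y)+\tfrac12\big(\phi_2(x)\tilde\phi_1(y)-\phi_1(x)\tilde\phi_2(y)\big).$$
Take first $\tilde\Phi=\Phi$. Then $\langle f,(H_q-z)^{-1}f\rangle$ differs from $(\mathcal Ff)^T\mathbf M\,\mathcal Ff$ by an entire function. By Stieltjes inversion,
$$d\mu_f=(\mathcal Ff)^Td\Omega\,\mathcal Ff. \tag{3.3}$$
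Now set $d\sigma=(\mathcal Ff)^Td\Omega\,\tilde{\mathcal F}\tilde f$. The bound on $|\sigma|$ follows from Cauchy–Schwarz.

For any bounded open interval $I$, the Herglotz representation shows that
$$(\mathcal Ff)^T\mathbf M\,\tilde{\mathcal F}\tilde f-\int_I\frac{d\sigma(\lambda)}{\lambda-z}$$
continues analytically across $I$. This proves (3.2). ∎

**Proposition 3.2.** *Each $q_0\in\mathcal V$ has at most one $t$-evolute.*

*Proof.* Let $q$ and $\tilde q$ be two. By (3.3), $\mathcal F$ extends to an isometry $L^2(\mathbb R)\to L^2(\Omega)$ that turns functions of $H_q$ into multiplication operators.

This isometry is onto. Indeed, if $v$ is orthogonal to its range, then $(\mathcal Ff)^Td\Omega\,\bar v=0$ for every $f$. As $f$ runs through a countable set that is dense in each $L^2(-j,j)$, the vectors $\mathcal Ff(\lambda)$ span $\mathbb C^2$ for every $\lambda$. So $v=0$.

Thus $V=\mathcal F^{-1}\tilde{\mathcal F}$ is a real unitary operator with $VH_{\tilde q}=H_qV$. In the notation of Lemma 3.1, $\langle f,V\tilde f\rangle=\sigma(\mathbb R)$.

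Suppose $f,\tilde f\in L^2$ are supported on opposite sides of an interval of length $d>0$. In (3.2), pair the left function with the minus solution and the right function with the plus solution. The function $1/W=g(0;\kappa,q_0)$ is bounded on each ray. So (3.1) gives, on each ray,
$$|K|\le e^{-d\operatorname{Re}\kappa+o(|\kappa|)}.$$
The Cauchy transform in (3.2) also tends to $0$ on each ray. Hence $E$, as a function of $z$, has finite order and tends to $0$ on every ray except possibly one. By Phragmén–Lindelöf, $E=0$. Consequently
$$\sigma(\mathbb R)=\lim_{r\to\infty}r^2K(r)=0.$$

It follows that $V$ commutes with $1_{(-\infty,x)}$ for every $x$. So $V$ is multiplication by a function with values $\pm1$. The functions in the domain of either operator are continuous and have no common zero, so this function is constant. Hence $q=\tilde q$. ∎

## 4. The propagation estimate

Let $q$ be a regular solution with datum $q_0$, and let $|t|\le T$. In this section $G$, $\nu_L$, $\varepsilon_N$ and $\eta$ refer to $q_0$. Evolve $\Phi_0$ by the Lax equation
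$$\psi_t=(2q-4\kappa^2)\psi'-q'\psi. \tag{4.1}$$
This evolution preserves the equation $H_{q(t)}\psi=z\psi$ and preserves Wronskians. For fixed $x$ it is a linear ODE in $t$ for $(\psi,\psi')$. Its coefficients are polynomial in $z$ and bounded in $x$, so it also preserves square integrability at either end. Thus $\Phi(t)$ is a linked system for $q(t)$. We write $\psi_\pm(t,x)$ for its Weyl solutions.

Apply Lemma 3.1 to a unit vector $f\in L^2$ at time $t$ and a Dirac mass at time $0$. The Cauchy transform in (3.2) then equals $(p_1-p_2)/\kappa$, with $\operatorname{Re}p_j\ge0$ and $p_j(1)\lesssim1$. Therefore
$$K=\langle f,\psi_\pm(t)\rangle\,\psi_\mp(0,L)/W\quad\text{satisfies}\quad\log^+|K-E|\le\omega, \tag{4.2}$$
uniformly in $f$, $t$ and $L$.

**Lemma 4.1.** *Let $K$ be as in (4.2). Suppose $\log|K|\le4T|\kappa|^3+h$ on $\Pi$, with $h\ge0$ harmonic. Let $N\ge2$. For almost every $k\in[-2N,2N]$ the following holds. If*
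$$\log^+|K(\sqrt N+ik')|\lesssim\log N\quad\text{for }|k'-k|\le N/4,$$
*then*
$$\log^+|K(ik)|\le\omega(ik)+C\log N+C(1+h(1))N^4e^{-\sqrt N/4}.$$

*Proof.* Consider the rectangle $|\operatorname{Re}\kappa|\le\sqrt N$, $|\operatorname{Im}\kappa-k|\le N/4$. On its right side, $\log^+|E|\lesssim\log N$. The same holds on its left side, because $|E(-\bar\kappa)|=|E(\kappa)|$. On the other two sides, Lemma 2.1 gives $\log^+|E|\lesssim(1+h(1))N^4$.

By the maximum principle, throughout the rectangle
$$\log^+|E|\lesssim\log N+(1+h(1))N^4\,\frac{\cos(\operatorname{Re}\kappa/\sqrt N)\cosh((\operatorname{Im}\kappa-k)/\sqrt N)}{\cosh(\sqrt N/4)}.$$
Evaluate at $\kappa=ik$ and use (4.2). ∎

**Proposition 4.2.** *Let $f$ be real with $\|f\|_{L^2}=1$ and compact support in $\{\pm x\ge0\}$. Put*
$$F_\pm(\kappa)=e^{\mp4\kappa^3t}\langle f,\psi_\pm(t)\rangle,\qquad \Gamma_\pm(k)=\log^+|F_\pm(ik)|.$$
*Then*
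$$\log|F_\pm|\le\mathcal P\big[\log|F_\pm(i\,\cdot)|\big]\le\mathcal P[\Gamma_\pm]. \tag{4.3}$$
*There is $C_0=C_0(T,\|q_0\|_X)$ such that, for $N\ge2$ and $L\ge C_0N^2$,*
$$\int_{-N}^N(\Gamma_\pm-\nu_{\mp L}')_+\,dk\lesssim N\log N. \tag{4.4}$$
*Consequently*
$$\int_{-1}^1\Gamma_\pm\lesssim1,\qquad\int_{N/2\le|k|\le N}\Gamma_\pm\lesssim N^2\varepsilon_N,\qquad \mathcal P[\Gamma_\pm](r)\lesssim r\eta(r)\quad(r\ge1). \tag{4.5}$$

*Proof.* By reflection it suffices to treat $F=F_-$ and $\Gamma=\Gamma_-$. We may assume $F\not\equiv0$.

*Step 1: a qualitative bound.* Let $c$ be the limit of $q$ at spatial infinity, and let $\mu=\sqrt{\kappa^2+c}$. Let $j(t,x)=e^{\mu x}(1+O(|\mu|^{-1}))$ be the Jost solution at $-\infty$. Letting $x\to-\infty$ in (4.1) gives
$$\psi_-(t,x)=e^{(2c-4\kappa^2)\mu t}\,j(t,x)/j(0,0).$$
Since $(2c-4\kappa^2)\mu=-4\kappa^3+O(|\kappa|^{-1})$, the function $F$ is bounded for large $\kappa\in\Pi$.

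Since $\psi_-=\phi_1+m_-\phi_2$, the quotient $F/(1+m_-/\kappa)$ is bounded on bounded subsets of $\Pi$. So $F$ is a bounded analytic function times the outer function $1+m_-/\kappa$. This proves (4.3) and shows that $\mathcal P[\Gamma]$ is finite. No constant from this step is used below.

*Step 2: comparison with the data.* Let $N_0$ be a large dyadic number, and put $A=\mathcal P[\Gamma](N_0)/N_0$. The constants in this step are independent of $N_0$ and $A$. Consider
$$K=\langle f,\psi_-(t)\rangle\psi_+(0,L)/W=F\,e^{-4\kappa^3t}\,G(0,L).$$
By (2.4) and (4.3),
$$\log|K|\le\mathcal P[\Gamma]+4T|\operatorname{Re}\kappa^3|-L\operatorname{Re}\kappa+\omega.$$

Let $N\ge N_0$ and $\kappa=\sqrt N+ik'$ with $|k'|\le2N$. Then $|\operatorname{Re}\kappa^3|\lesssim N^{5/2}$, and (2.1) gives $\mathcal P[\Gamma](\kappa)\lesssim AN^{3/2}$. So Lemma 4.1 applies for $|k|\le N$ whenever
$$L\ge L_N:=C(N^2+AN).$$
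We take $h=\mathcal P[\Gamma]+\omega$, for which $h(1)\lesssim1+N_0^2A$.

On the imaginary axis $|F|=|K|/|G(0,L)|$. Using (2.4) and (2.2), we obtain
$$\int_{-N}^N(\Gamma-\nu_L')_+\,dk\lesssim N\log N+(1+A)N^7e^{-\sqrt N/4}. \tag{4.6}$$

*Step 3: closing the estimate.* Use (4.6) with $L=L_N$, together with (2.6):
$$\begin{aligned}A&\lesssim N_0^{-2}\int_{|k|\le N_0}\Gamma+\sum_{N>N_0}N^{-2}\int_{N/2\le|k|\le N}\Gamma\\&\lesssim\frac{L_{N_0}}{N_0^2}+\sum_{N>N_0}\frac{L_N\varepsilon_N}{N^2}+\sum_{N\ge N_0}\frac{\log N+A}{N}\ \lesssim\ 1+\frac A{N_0}.\end{aligned}$$
Fix $N_0$ large. Since $A$ is finite, we get $A\lesssim1$. Now (4.6) gives (4.4); for $N<N_0$, use the case $N=N_0$ and enlarge $C_0$. Finally, (4.4) and (2.6) give (4.5). ∎

**Corollary 4.3.** *Let $|t|\le T$. The norms $\|\psi_\pm(t)\|_{L^2(x,\pm\infty)}$ are bounded locally uniformly in $(x,\kappa)\in\mathbb R\times\Pi$, in terms of $T$ and $\|q_0\|_X$. In each sector,*
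$$\log\|\psi_\pm(t)\|_{L^2(x,\pm\infty)}\le\mp\operatorname{Re}(\kappa x-4\kappa^3t)+C\big(|x|+|\kappa|\eta(|\kappa|)\big). \tag{4.7}$$
*For all $\kappa\in\mathbb C$ and $\varrho>0$,*
$$\log^+\|\Phi(t)\|_{L^2(-\varrho,\varrho)}\lesssim_\varrho(1+|\kappa|)^4. \tag{4.8}$$

*Proof.* Apply Proposition 4.2 with the origin moved to $x$, and use (2.10) to restore the normalization. For real unit vectors $f$ with compact support in the relevant half-line, this gives
$$\log|\langle f,\psi_\pm(t)\rangle|\le\mp\operatorname{Re}(\kappa x-4\kappa^3t)+h(\kappa).$$
Here $h\ge0$ is harmonic and $h(r)\lesssim|x|+r\eta(r)$ for $r\ge1$. The first two claims follow from (2.1) and duality.

For (4.8), use
$$\phi_1=(m_-\psi_++m_+\psi_-)/W,\qquad \phi_2=(\psi_--\psi_+)/W.$$
Since $\log^+|m_\pm|+\log^+|1/W|\le\omega$, Lemma 2.1 applies to $\langle f,\phi_j(t)\rangle$. ∎

## 5. Convergence, and the proof of Theorem 1

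For $q\in\mathcal V$ and real $\kappa\ge1$ define
$$a_\kappa=e^{-\theta_\kappa}=\frac1{2\kappa g},\qquad J_\kappa=\tfrac32a_\kappa\theta_\kappa'^2+2\kappa^2(a_\kappa-1)^2(a_\kappa+2)\ge0.$$
We omit the subscript when $\kappa=1$. Since $u_\pm=\frac12\theta_\kappa'\mp\kappa a_\kappa$, the Riccati equation gives
$$q=\tfrac12\theta_\kappa''+\tfrac14\theta_\kappa'^2+\kappa^2(a_\kappa^2-1),\qquad 2qa_\kappa=-a_\kappa''+J_\kappa+4\kappa^2(a_\kappa-1). \tag{5.1}$$
Thus (1.2) is the same as $\partial_ta_\kappa+a_\kappa'''=J_\kappa'$.

The parameter $\beta$ in the next proposition is needed only for Theorem 2.

**Proposition 5.1.** *Let $q_n$ be regular solutions whose data are bounded in $X$ and converge to $q_0$ in $H^{-1}_{\rm loc}$. Let $I$ be a bounded open interval and $\beta\in\mathbb R$. Let $\eta_*$ be a bounded function with $\eta_*(r)\ge r^{-1/2}$ and $\eta_*(r)\to0$ as $r\to\infty$. Suppose that, for every $x$ and every $\kappa$ in each sector,*
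$$\limsup_n\sup_{t\in I}\Big\{\log\|\psi^n_\pm(t)\|_{L^2(x,\pm\infty)}\pm\operatorname{Re}\big(\kappa(x+\beta)-4\kappa^3t\big)\Big\}\le C\big(|x|+|\kappa|\eta_*(|\kappa|)\big). \tag{5.2}$$
*Then $q_n$ converges in $L^1_{\rm loc}(I;H^{-1}_{\rm loc})$ to some $q$. For almost every $t\in I$, $q(t,\cdot-\beta)$ is the $t$-evolute of $q_0$. Moreover $a^n\to a$ and $J^n\to J$ in $L^1_{\rm loc}(I\times\mathbb R)$.*

*Proof.* We drop the index $n$ in identities that hold for each regular solution.

*Step 1: displacement and smoothing.* For real $\kappa\ge1$ put
$$Y_\kappa=\frac1{2\kappa}\log\frac{\psi_-}{\psi_+},\qquad D_\kappa=Y_\kappa-x-\beta+4\kappa^2t.$$
By (4.1) and (5.1),
$$Y_\kappa'=a_\kappa,\qquad\partial_tY_\kappa=(2q-4\kappa^2)a_\kappa,\qquad\partial_tD_\kappa+D_\kappa'''=J_\kappa. \tag{5.3}$$
From $(\psi_-/\psi_+)'=W\psi_+^{-2}$, its mirror image, and Cauchy–Schwarz,
$$e^{2\kappa Y_\kappa(x)}\ge\frac{W\kappa^{-2}}{\|\psi_+\|^2_{L^2(x-1/\kappa,\infty)}},\qquad e^{-2\kappa Y_\kappa(x)}\ge\frac{W\kappa^{-2}}{\|\psi_-\|^2_{L^2(-\infty,x+1/\kappa)}}.$$
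Here $W\approx\kappa$. So (5.2) bounds $D^n_\kappa$ at each $x$. Since $Y_\kappa$ is increasing in $x$, bounds on a finite grid give
$$\limsup_n\|D_\kappa^n\|_{L^\infty(I\times[-\varrho,\varrho])}\lesssim_\varrho\eta_*(\kappa). \tag{5.4}$$
Testing the last identity in (5.3) against $0\le\chi\in C_c^\infty(I\times\mathbb R)$, we get
$$\limsup_n\iint\chi J_\kappa^n\lesssim_\chi\eta_*(\kappa). \tag{5.5}$$

Using (4.7) in place of (5.2), the same argument bounds $Y^n_\kappa$ in $L^\infty_{\rm loc}$ and $J^n_\kappa$ in $L^1_{\rm loc}$, for each fixed $\kappa$. Hence $a^n_\kappa$ is bounded in $L^3_{\rm loc}$.

We need one more bound. For $\kappa=1$, (4.1) implies
$$(\partial_t+\partial_x^3)\int_{-\infty}^x\psi_-^2=6(\psi_-'^2-\psi_-^2),$$
and there is a mirror identity for $\psi_+$. By Corollary 4.3, $\psi_\pm'$ are therefore bounded in $L^2_{\rm loc}(\mathbb R^2)$. Since $\theta'=u_++u_-$,
$$\theta'^2/a\le4W^{-1}\big(e^{2Y}\psi_+'^2+e^{-2Y}\psi_-'^2\big).$$
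Thus
$$(a+a^{-1})\theta'^2+a^3\quad\text{is bounded in }L^1_{\rm loc}(\mathbb R^2), \tag{5.6}$$
with bounds that depend on the data only through their $X$ norms.

*Step 2: limits at a single time.* Suppose that, along a subsequence, $t_n\in I$, $t_n\to t$, and $q_n(t_n)\to p$ in $H^{-1}_{\rm loc}$. By (4.8) and continuous dependence for the ODE, the Cauchy data of $\Phi_n(t_n)$ are bounded locally uniformly in $z$. By Montel's theorem, a further subsequence of $\Phi_n(t_n)$ converges to a real entire system for $p$. This system has Wronskian $1$ and satisfies (4.8).

Also $m_\pm^n\to m_\pm$. By Corollary 4.3 and Fatou's lemma, the limit is a linked system. By (5.2), $p(\cdot-\beta)$ is the $t$-evolute of $q_0$.

*Step 3: convergence in measure.* Fix a compact interval $I'\subset I$ and $\epsilon>0$. By (5.5) there are $\kappa_j$ and $n_j$, $j\ge1$, such that
$$\int_{I'}\int_{-j}^jJ^n_{\kappa_j}\le\epsilon4^{-j}\qquad(n\ge n_j).$$
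So there is a set $Z_n\subset I'$ of measure at most $\epsilon$ such that, for $t\in I'\setminus Z_n$,
$$\int_{-j}^jJ^n_{\kappa_j}(t)\,dx\le2^{-j}\quad\text{whenever }n_j\le n.$$
This inequality implies $\|(a^n_{\kappa_j})^{1/2}-1\|^2_{H^1(-j,j)}\lesssim2^{-j}$. For large $j$, (5.1) then writes $q_n(t)$ on $(-j,j)$ as a term of size $O(2^{-j/2})$ in $H^{-1}$ plus a function bounded by $C\kappa_j^2$. Hence any sequence $q_n(t_n)$ with $t_n\in I'\setminus Z_n$ and $n\to\infty$ is precompact in $H^{-1}_{\rm loc}$.

Let $d$ be a complete metric for $H^{-1}_{\rm loc}$. Suppose $q_n$ is not Cauchy in measure on $I'$. Then there are $\epsilon>0$ and pairs $n,n'\to\infty$ for which $d(q_n(t),q_{n'}(t))>\epsilon$ on a set of measure greater than $2\epsilon$. For each pair choose such a time outside $Z_n\cup Z_{n'}$, and pass to a subsequence along which the times and both potentials converge. Step 2 then produces two different $t$-evolutes of $q_0$. This contradicts Proposition 3.2.

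So $q_n$ converges in measure to some $q$. By Step 2, $q(t,\cdot-\beta)$ is the $t$-evolute for almost every $t$. By continuity of the Weyl solutions, $a_\kappa^n$, $\partial_x\theta^n_\kappa$ and $J_\kappa^n$ converge locally in measure on $I\times\mathbb R$. In view of the $L^3$ bound, $a_\kappa^n\to a_\kappa$ in $L^2_{\rm loc}$.

By (5.5) and Fatou's lemma, $J_\kappa\to0$ in $L^1_{\rm loc}$ as $\kappa\to\infty$. In particular,
$$\theta_\kappa'\to0\quad\text{locally in measure as }\kappa\to\infty. \tag{5.7}$$

*Step 4: no concentration.* Let $\chi=\varphi^2$ with $\varphi\in C_c^\infty(I\times\mathbb R)$ real. Consider the space-time pairing
$$Q_\kappa=\big\langle(2q-4\kappa^2(a_\kappa-1))a,\chi\big\rangle,$$
and its analogue $Q^n_\kappa$ for $q_n$. By (5.1),
$$Q_\kappa=\iint\chi J+\iint\big[-\chi''a+4\chi(a-1)-4\kappa^2\chi(a_\kappa-1)a\big].$$
The last integral passes to the limit in $n$. Hence, for every $\kappa$,
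$$\limsup_n\iint\chi J^n-\iint\chi J=\limsup_nQ_\kappa^n-Q_\kappa. \tag{5.8}$$

For regular solutions, (5.3) gives the identity
$$(2q-4\kappa^2(a_\kappa-1))a=\partial_t(D_\kappa a)-\partial_x(D_\kappa Y_t)-4a(a_\kappa-1),$$
where $Y_t=-a''+J-4$. Integrating by parts, and omitting $n$ on the right,
$$Q^n_\kappa=\iint D_\kappa\big[-\chi_ta+\chi'(J-4)+\chi''a'\big]+\iint(a_\kappa-1)\big[\chi'a'-4\chi a\big].$$
By (5.6), $a'=-\sqrt a\cdot\sqrt a\,\theta'$ is bounded in $L^{3/2}_{\rm loc}$. Also $|a_\kappa-1|^3\le J_\kappa$. Therefore (5.4) and (5.5) give
$$\limsup_n|Q_\kappa^n|\lesssim\eta_*(\kappa)^{1/3}.$$

For the limit $q$, the first identity in (5.1) gives
$$Q_\kappa=\iint a\Big[\varphi\theta_\kappa'(\varphi\theta'-2\varphi')+\tfrac12\varphi^2\theta_\kappa'^2+2\kappa^2\varphi^2(a_\kappa-1)^2\Big].$$
The negative part of this integrand is at most $\frac12a(\varphi\theta'-2\varphi')^2$, which is integrable. By (5.7) the negative part tends to $0$ in measure. So $\liminf_{\kappa\to\infty}Q_\kappa\ge0$.

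Letting $\kappa\to\infty$ in (5.8), we find $\limsup_n\iint\chi J^n\le\iint\chi J$. Since $J^n\ge0$ converges in measure, Scheffé's lemma gives $J^n\to J$ in $L^1_{\rm loc}$.

Finally, for every $\Lambda>0$,
$$\theta'^2\le\Lambda J+\Lambda^{-1}\theta'^2/a.$$
With (5.6), this shows that $(\partial_x\theta^n)^2$ is locally uniformly integrable. So $\partial_x\theta^n\to\theta'$ in $L^2_{\rm loc}$. By (5.1), $q_n\to q$ in $L^1_{\rm loc}(I;H^{-1}_{\rm loc})$. ∎

**Proof of Theorem 1.** Choose a real Schwartz function $\rho$ with $\rho(0)=1$ and Fourier support in a small neighbourhood of $0$. For $q_0\in X$, the functions
$$q_0^{(j)}=\rho(x/j)P_{\le j}q_0$$
are Schwartz and converge to $q_0$ in distributions. They satisfy $b_N(q_0^{(j)})\lesssim\sum_{M\sim N}b_M(q_0)$. So the approximants of all the members of a tame set form a tame set.

Take any tame sequence of Schwartz data converging to $q_0$, and apply a common Galilean normalization. By (4.7), hypothesis (5.2) holds on every bounded interval, with $\beta=0$ and with $\eta_*$ the supremum of $\eta$ over the sequence. Hence the solutions converge. Interlacing two sequences shows that the limit depends only on $q_0$. We call it $Sq_0$.

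This gives (a). Property (b) follows by a diagonal choice of approximants. Uniqueness of $S$ holds because every $q_0\in X$ is a tame limit of Schwartz functions.

The bound in (c) follows from (5.6), (5.1) and translation invariance. For the continuity, let $q_{0,n}\to q_0$ in $X$ and let $x_n$ be arbitrary. The sequences $q_{0,n}(\cdot+x_n)$ and $q_0(\cdot+x_n)$ are tame. Every subsequence has a further subsequence along which they have a common limit. By (b), the difference of their solutions tends to $0$ in $L^1([-T,T];H^{-1}(0,1))$. This proves (c).

For (d), note that in the normalized frame $q(t)\in\mathcal V$ for almost every $t$. By Proposition 5.1 we may pass to the limit in
$$\int\varphi\,a^n(t)\,dx=\int\varphi\,a^n(0)\,dx+\int_0^t\!\!\int\big(\varphi'''a^n-\varphi'J^n\big)\,dx\,ds,$$
and likewise with time-dependent test functions. Undoing the Galilean map gives (d) for $\kappa^2=1+c$. Every sufficiently large $c$ is allowed. ∎

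## 6. The endpoint: proof of Theorem 2

We first compute the effect of a single long wave packet.

**Lemma 6.1.** *Let $q$ be a Schwartz solution. Let $\tau>0$ and let $\rho\in C_c^\infty((0,\tau))$ be real. Put*
$$v_n(x)=\rho(x/n^2)\cos(2nx),\qquad\beta=\tfrac14\|\rho\|_{L^2}^2.$$
*As $n\to\infty$ through dyadic values, $S(q(0)+v_n')\to q(t,x+\beta)$ in $L^1_{\rm loc}((\tau,\infty);H^{-1}_{\rm loc})$.*

*Proof.* We have $b_N(v_n')\lesssim\min(N/n,n/N)$. So the data are bounded in $X$, and they satisfy
$$\varepsilon_N\lesssim N^{-1/2}+\min(N/n,n/N). \tag{6.1}$$
They converge locally to $q(0)$. Apply a common Galilean normalization with constant $c$.

By Proposition 5.1, it suffices to verify (5.2) on $I=(\tau,T)$ with $\eta_*(r)=r^{-1/2}$. The argument below is unaffected by a fixed translation of the data. By (2.10) we may therefore take $x=0$. We must show that, for fixed $\kappa$ in a sector,
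$$\log|F_\pm(\kappa)|\le\mp\beta\operatorname{Re}\kappa+C|\kappa|^{1/2}+o(1)\qquad(n\to\infty), \tag{6.2}$$
uniformly in $f$ and $t\in I$.

*Step 1: the measures.* Let $L=\ell n^2$ with $\ell\ge\tau$ fixed. Let $\tilde\nu_{\pm L}$ be the image of $n^{-2}\nu_{\pm L}$ under $k\mapsto k/n$. We claim that, vaguely on $\mathbb R\setminus\{0\}$,
$$\tilde\nu_L\to\tfrac{\pi\beta}2(\delta_1+\delta_{-1}),\qquad\tilde\nu_{-L}\to0. \tag{6.3}$$

Fix $r>0$. Lemma 2.2(a) gives, in the norm $\|\cdot\|_{\rm ul}$,
$$w_{rn}=\rho(x/n^2)\operatorname{Re}\frac{ie^{2inx}}{r+i}+O(n^{-1/2}).$$
The fixed point equation for $w$ also gives $\|w_{rn}\|_{L^\infty}\lesssim_r1$. Integrate (2.3) over $[0,L]$ and use (2.5). The result is
$$\frac2\pi\int\frac{r^2}{r^2+k^2}\,d\tilde\nu_L\ \longrightarrow\ c\ell-\frac{2\beta}{1+r^2}=(c\ell-2\beta)+\frac{2\beta r^2}{r^2+1}.$$
The measures are even, so the continuity theorem for Stieltjes transforms gives the first limit in (6.3). The second follows in the same way, since there is no packet on $[-L,0]$.

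*Step 2: the positive parts.* Fix a large dyadic number $\Lambda$. By (4.5) and (6.1), the frequencies $|k|\notin[n/\Lambda,\Lambda n]$ contribute $O(|\kappa|^{1/2}+|\kappa|/\Lambda)$ to $\mathcal P[\Gamma_\pm](\kappa)$.

On the remaining frequencies, the Poisson kernel equals $(1+o(1))\operatorname{Re}\kappa/(\pi k^2)$. There we use (4.4) with $N=\Lambda n$ and $L=C_0\Lambda^2n^2$, together with (6.3). These frequencies contribute at most $\beta\operatorname{Re}\kappa+o(1)$ for $\Gamma_-$, and $o(1)$ for $\Gamma_+$.

Letting $n\to\infty$ and then $\Lambda\to\infty$, we obtain
$$\mathcal P[\Gamma_-](\kappa)\le\beta\operatorname{Re}\kappa+C|\kappa|^{1/2}+o(1),\qquad\mathcal P[\Gamma_+](\kappa)\le C|\kappa|^{1/2}+o(1). \tag{6.4}$$
This proves (6.2) for $F_-$.

*Step 3: the packet has passed.* Let $L=\tau n^2$ and
$$K=\langle f,\psi_+(t)\rangle\psi_-(0,L)/W=F_+\,e^{4\kappa^3t}\,\frac{g(0)g(L)}{G(0,L)},$$
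where $g$ and $G$ refer to the data. By (2.4),
$$\log|K|\le\mathcal P[\Gamma_+]+\mathcal P[\nu_L]+\operatorname{Re}(4\kappa^3t+L\kappa)+\omega.$$

Let $\kappa=\sqrt n+ik'$ with $n/2\le|k'|\le2n$. Step 1 gives $\mathcal P[\nu_L](n)\lesssim n$, and (4.5) gives $\mathcal P[\Gamma_+](1)\lesssim1$. By (2.1), both Poisson integrals at $\kappa$ are $O(n^{3/2})$. On the other hand, since $t\ge\tau$,
$$\operatorname{Re}(4\kappa^3t+L\kappa)=\sqrt n\,(4tn-12tk'^2+\tau n^2)\le-\tau n^{5/2}$$
for large $n$. Thus $|K(\kappa)|\le1$.

Apply Lemma 4.1 with $N=n$ and $h(1)\lesssim n^2$. Together with (2.4), it gives
$$\log|F_+(ik)|\le-\nu_L'(k)+\omega(ik)+C\log n\qquad\text{for a.e. }|k|\in[3n/4,3n/2].$$

The measure $\nu_L$ is absolutely continuous on this set. Indeed, by the Jost representation, $G(0,L)$ extends continuously and without zeros to the points $ik$ with $k^2>c$, and the factors $1+p_j$ in (2.8) are outer.

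By (6.3) and (2.2), this set therefore contributes at most $-\beta\operatorname{Re}\kappa+o(1)$ to $\mathcal P[\log|F_+(i\,\cdot)|](\kappa)$, for fixed $\kappa$. The rest of the axis contributes at most $\mathcal P[\Gamma_+](\kappa)$. Now (4.3) and (6.4) prove (6.2) for $F_+$. ∎

**Proof of Theorem 2.** Fix $\tau>0$ and a real $\rho\in C_c^\infty((0,\tau))$ with $\|\rho\|_{L^2}^2=4\beta$. Let $m$ be a large integer.

Apply Lemma 6.1 $m$ times with the profile $\rho/\sqrt m$, each time to the Schwartz solution obtained at the preceding step. Each step translates the solution by $\beta/m$, up to an arbitrarily small error in $L^1_{\rm loc}((\tau,\infty);H^{-1}_{\rm loc})$. Choose the frequencies to increase so rapidly that the packets have disjoint supports.

The sum $v$ of the packets then satisfies $\|v\|_{L^\infty}\le\|\rho\|_{L^\infty}/\sqrt m$, and $S(q(0)+v')$ is as close to $q(t,x+\beta)$ as we wish. A diagonal choice, with $\tau\to0$ and $m\to\infty$ sufficiently fast, gives the sequence in the theorem.

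Finally, $\|v'\|_{H^{-1}_{\rm ul}}\lesssim\|v\|_{L^\infty}$, and a nonzero Schwartz function differs from all its translates. This proves the discontinuity. ∎

## 7. Proof of Proposition 3

Normalize so that $q(t)\in\mathcal V$ for all $t$. By Propositions 3.2 and 5.1, it suffices to show that $q(t)$ is a $t$-evolute of $q(0)$.

By analyticity, (1.2) holds for all $\kappa\in\Pi$. So the first two equations in (5.3), with $Y_\kappa(0,0)=0$, define a function $Y_\kappa\in C_tH^2_{\rm loc}\cap C^1_tH^{-1}_{\rm loc}$. The functions
$$\psi_\pm(t,x)=\big(a_\kappa(0,0)/a_\kappa(t,x)\big)^{1/2}e^{\mp\kappa Y_\kappa(t,x)}$$
are Weyl solutions of $q(t)$ with Wronskian $W$. Let $U_t$ be the linear map that sends $\psi_\pm(0)$ to $\psi_\pm(t)$, and put $\Phi(t)=U_t\Phi_0$.

*Asymptotics.* Let $\kappa\to\infty$ in a sector. Write $q(t)=f_0+f_1'$ with $\|f_j\|_{\rm ul}\lesssim1$. Since $2\kappa R_\kappa$ is an approximate identity, $R_\kappa q(t)\to0$ in $L^2_{\rm loc}$.

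By Lemma 2.2(a) and its mirror image, $J_\kappa(t)\to0$ in $L^1_{\rm loc}$, boundedly in $t$. Also $a_\kappa\to1$ uniformly. The last identity in (5.3), with $\beta=0$, now gives $D_\kappa(t,x)\to0$. Finally, Lemma 2.2(a) gives $\|\psi_\pm\|_{L^2(x,\pm\infty)}\lesssim|\psi_\pm(x)|$. This proves (3.1).

*Entire continuation.* Use the bi-Lipschitz coordinate $y=Y_1(t,x)$. Put $\zeta=\kappa^2-1$ and write $Y_\kappa=Z(t,y)$. For a test function $\varphi$,
$$\frac d{dt}\int Z\varphi\,dy=\langle\partial_tY_\kappa,\varphi(Y_1)a\rangle-\langle\partial_tY_1,\varphi(Y_1)a_\kappa\rangle=-4\zeta\int a_\kappa\varphi\,dy.$$
The first equality follows by mollifying $Y_1$ and $Y_\kappa$ in $x$.

Thus $Z_t=-4\zeta aZ_y$. The function $Z_y=a_\kappa/a$ is locally bounded away from zero and lies in $L^\infty_tH^1_{\rm loc}\cap W^{1,\infty}_tL^2_{\rm loc}$. The functions $f=\sqrt a\,\psi_\pm$ are constant multiples of $Z_y^{-1/2}e^{\mp\kappa Z}$. By the Liouville transformation and the chain rule,
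$$f_{yy}=(1+\zeta a^{-2})f,\qquad f_t=2\zeta a_yf-4\zeta af_y.$$
In particular,
$$\frac d{dt}\int\varphi f\,dy=-2\zeta\int a(\varphi_yf+3\varphi f_y)\,dy. \tag{7.1}$$

Let $|\zeta|<\varrho$ with $\varrho\ge1$. Let $\varphi$ be an even mollifier of width $\epsilon\varrho^{-1/2}$, with $\epsilon$ small. Since $a\approx1$, the pair
$$\Big(\int\varphi f\,dy,\ \int\varphi f_y\,dy\Big)$$
is a system of coordinates on the solutions of $f_{yy}=(1+\zeta a^{-2})f$. These coordinates are analytic in $\zeta$, and after rescaling they are uniformly close to the Cauchy data at $0$.

By (7.1), applied to $\varphi$ and $\varphi_y$, the pair solves a linear ODE in $t$. The coefficients are analytic in $|\zeta|<\varrho$ and bounded by a fixed power of $\varrho$. Since $\varrho$ is arbitrary, $\Phi(t)$ extends to an entire function of finite order. It is real for $\kappa>0$ and has Wronskian $1$. Hence $q(t)$ is a $t$-evolute of $q(0)$. ∎
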